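\documentclass[12pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lipschitz interfaces for L\'evy operators]{On De Giorgi's problem for symmetric L\'evy operators:\\ rigidity of Lipschitz interfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded entire solutions of $Lu=W'(u)$ in $\R^N$, where $L$ is a symmetric L\'evy operator and $W$ has nondegenerate wells. In every dimension, we prove that $u$ is one-dimensional if it is monotone in $N$ independent directions. The same holds if $u$ joins the wells of a double-well potential and one level set stays at bounded distance from a Lipschitz graph. The results cover measurable anisotropic kernels of every order, convolution operators and mixed local and nonlocal operators. They extend the theorem of Barlow, Bass and Gui to this setting.
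\end{abstract}

\maketitle

\section{Introduction}

De Giorgi asked whether the bounded solutions of $\Delta u=u^3-u$ in $\R^N$ that are monotone in one direction depend on a single Euclidean variable. The answer is positive for $N\le3$ \cite{GG,AC} and negative for $N\ge9$ \cite{dPKW}. For $N\le 8$ it is positive when $u\to\pm1$ along that direction \cite{Sa09}, a condition removed in the preprint \cite{OA}. The dimension ceases to matter when the level sets have bounded slope. Indeed, Barlow, Bass and Gui \cite{BBG} proved that, for every $N$, a monotone solution joining the two wells is one-dimensional if its level sets are Lipschitz graphs. This is the analogue for phase transitions of Moser's theorem \cite{Mo} on minimal graphs with bounded gradient.

Much of this theory is now available for the fractional Laplacian, see \cite{Sa18,Sa19,DSeV,GJL}. Far less is known for nonlocal operators with general kernels. The results that we know of concern the plane \cite{HRSV,HV,RS}, uniform limits in one direction \cite{FS}, or smooth homogeneous kernels of order less than one \cite{DSeV}. To our knowledge, it has been open whether the theorem of \cite{BBG} holds for general kernels in dimension $N\ge3$. We show that it does.

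We consider bounded solutions of
\begin{equation}\label{eq}
Lu=W'(u)\qquad\text{in }\R^N,
\end{equation}
where $N\ge2$, $W\in C^2(\R)$ and
\[
Lu(x):=\operatorname{tr}\big(\mathsf A\,D^2u(x)\big)+\frac12\int_{\R^N}\big(u(x+z)+u(x-z)-2u(x)\big)\,\nu(dz).
\]
Here $\mathsf A$ is a nonnegative symmetric matrix, possibly zero, and $\nu$ is an even measure with $\int\min\{1,|z|^2\}\,d\nu<\infty$. Solutions are understood in the sense of distributions. We write
\[
m_-:=\operatorname{ess\,inf}u,\qquad m_+:=\operatorname{ess\,sup}u,
\]
and we denote by $X_t$ the L\'evy process generated by $L$. We make two assumptions on $L$.

\begin{itemize}
\item[($L1$)] There is $a>0$ such that $a+W''>0$ on $[m_-,m_+]$ and $\mathbb P(X_t\in Z)\le e^{-at}$ for every $t>0$ and every Borel set $Z$ of Lebesgue measure zero.
\item[($L2$)] We can write $\nu=\nu_0+K(z)\,dz$, where $\nu_0\ge0$ is even, $\int|z|^2\,d\nu_0<\infty$, and $K$ is even and vanishes in a ball $B_{r_0}$ with $r_0\ge1$. There is a bounded non-increasing function $k:[0,\infty)\to[0,\infty)$ such that
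\[
0\le K(z)\le k(|z|)\,|z|^{-N},
\]
and one of the following holds:
\begin{itemize}
\item[($a$)] $\int_0^\infty k(r)\,dr<\infty$;
\item[($b$)] $K(z)\ge\kappa\,k(|z|)\,|z|^{-N}$ for all $|z|\ge r_0$, with $\kappa>0$.
\end{itemize}
\end{itemize}

Assumption ($L1$) is a nondegeneracy condition. It holds for any $W$ if $X_t$ has a density, for instance if $\mathsf A$ is invertible. It also holds if the absolutely continuous part of $\nu$ has mass, finite or infinite, larger than $\max\{0,-W''\}$ on $[m_-,m_+]$. Indeed, after one jump from that part the law of $X_t$ is absolutely continuous.

Assumption ($L2$) concerns only the long jumps. It holds for every $\nu$ with finite second moment. It also holds if, for large $|z|$, the measure $\nu$ has a density which is at most $C|z|^{-N-2s}$ with $s>1/2$, or which is comparable to $|z|^{-N-2s}$ with any $s>0$. No isotropy, homogeneity or continuity of the kernel is required.

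Under these assumptions, we prove one-dimensional symmetry for:
\begin{itemize}
\item solutions that are monotone in a cone of directions, for potentials with any number of wells;
\item solutions with one Lipschitz level set, with no monotonicity or minimality assumption, for double-well potentials.
\end{itemize}
By Lemma \ref{lem:reg} below, bounded solutions have a continuous representative, and we always use it. We call $u$ \emph{one-dimensional} if $u(x)=U(x\cdot n)$ for some $U:\R\to\R$ and some unit vector $n$.

\subsection{Solutions that are monotone in a cone of directions}
Our first result makes no assumption on the limits of $u$.

\begin{theorem}\label{thm:1}
Let $u$ be a bounded solution of \eqref{eq}, and assume ($L1$) and ($L2$). Suppose that $W''>0$ at every point where the restriction of $W$ to $[m_-,m_+]$ attains its minimum. If $u$ is monotone in $N$ linearly independent directions, then $u$ is one-dimensional.
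\end{theorem}

In suitable coordinates, the monotonicity assumption reads $|\nabla_{x'}u|\le\Gamma\,\partial_{x_N}u$ for some constant $\Gamma$. The values $m_\pm$ are then critical points of $W$, see Section \ref{sec:layers}. Hence, for non-constant $u$, the condition on $W$ is automatic if all the critical points of $W$ are nondegenerate. This includes the Allen--Cahn potential and the periodic potential $1-\cos t$ of the Peierls--Nabarro model.

\subsection{Solutions with one Lipschitz level set}
We say that $W$ is a \emph{double-well potential} if
\[
W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)>0,\qquad W>0\text{ in }(-1,1).
\]

\begin{theorem}\label{thm:2}
Let $W$ be a double-well potential, let $u:\R^N\to[-1,1]$ solve \eqref{eq}, and assume ($L1$) and ($L2$). Suppose that $u(0,x_N)\to\pm1$ as $x_N\to\pm\infty$, and that
\[
\{u=t_0\}\subset\{|x_N-\varphi(x')|\le D_0\}
\]
for some $t_0\in(-1,1)$, some $D_0\ge0$ and some globally Lipschitz function $\varphi:\R^{N-1}\to\R$. Then $u$ is one-dimensional.
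\end{theorem}

For the most common operators, this gives the following answer to De Giorgi's question.

\begin{corollary}\label{cor}
Let $W$ be a double-well potential, and let $L$ be one of the following:
\begin{itemize}
\item[($i$)] a pure jump operator whose kernel is even, measurable and comparable to $|z|^{-N-2s}$, for some $s\in(0,1)$;
\item[($ii$)] the sum of such an operator and the Laplacian;
\item[($iii$)] the operator $Lu=j*u-u$, where $j$ is an even probability density with finite variance, provided that $W''>-1$ on $[-1,1]$.
\end{itemize}
Let $u:\R^N\to[-1,1]$ solve \eqref{eq}, with $u(x',x_N)\to\pm1$ as $x_N\to\pm\infty$. If $\{u=0\}$ is the graph of a globally Lipschitz function of $x'$, then $u$ is one-dimensional.
\end{corollary}

For $L=\Delta$, results of this type are in \cite{BBG,CC,Sa09}, see also \cite{Fa}, and we claim no novelty in that case. For $L=-(-\Delta)^s$ with $s\in(1/2,1)$, Savin \cite{Sa18} treats monotone solutions under a weaker, linear growth condition on the level set. The closest anisotropic result is due to Dipierro, Serra and Valdinoci \cite{DSeV}. They prove that asymptotically flat solutions are one-dimensional when $s<1/2$ and the kernel is $\|z\|^{-N-2s}$, for a norm with $C^{1,1}$ unit ball. The works \cite{Sa18,DSeV} use improvement of flatness, with barriers obtained by bending a one-dimensional profile. Our proofs use neither one-dimensional profiles nor a limiting perimeter functional, and they treat all orders $s$ at once.

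\begin{remark}
The symmetry of $L$ cannot be dropped. The conical fronts of \cite{HMR} solve $\Delta u-c\,\partial_{x_N}u=W'(u)$ and are monotone in a cone of directions.

Nor can ($L1$) be dropped, because of the discontinuous solutions studied in \cite{BC}. Take $Lu=j*u-u$ and $W(t)=\frac32(1-t^2)^2$, so that \eqref{eq} reads $j*u=6u^3-5u$. On $[-1,1]$, the cubic has an increasing inverse branch $g_+$ with values in $[3/4,1]$ and Lipschitz constant less than $1/2$. Let $g_-(t):=-g_+(-t)$. For any Lipschitz epigraph $E$, the map
\[
u\mapsto g_+(j*u)\mathbf 1_E+g_-(j*u)\mathbf 1_{\R^N\setminus E}
\]
is a contraction of the unit ball of $L^\infty$, and it preserves monotonicity in a cone of directions. Its fixed point is a solution with $\{u>0\}=E$.

We do not settle the case of degenerate wells, nor that of heavy singular tails, as in $-\sum_i(-\partial^2_{x_i})^s$.
\end{remark}

\subsection{The method}
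As in \cite{BCN2,GG,BBG}, we show that the quotient $\sigma=\partial_eu/\partial_{x_N}u$ is constant. The idea that $\sigma$ is harmonic for a process which behaves like an $(N-1)$-dimensional one is due to \cite{BBG}. We implement it as follows.

First, the resolvent of $L$ turns \eqref{eq} into a convolution equation. A Hamiltonian identity, in the spirit of \cite{Gui}, shows that $u$ is close to a well outside finitely many layers of bounded thickness. We then eliminate the region between the layers by summing a geometric series. This makes $\sigma$ harmonic for a symmetric jump kernel on finitely many copies of $\R^{N-1}$, to which we apply a nonlocal De Giorgi--Moser argument, see \cite{Ka,CKW}. The layers may drift apart, so this does not give a Liouville theorem directly. It does show that some layer has asymptotically the largest slope and some layer the smallest. Since layers cannot cross, these two slopes coincide.

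Theorem \ref{thm:2} is reduced to Theorem \ref{thm:1} by sweeping with a subsolution and then sliding. This scheme is due to Berestycki, Caffarelli and Nirenberg \cite{BCN}. It was carried out for the fractional Laplacian in Lipschitz epigraphs by Dipierro, Soave and Valdinoci \cite[Section 4]{DSoV}.

\medskip
\noindent\textbf{Notation.} We set $d:=N-1$ and write $x=(x',x_N)\in\R^d\times\R$. Balls in $\R^N$ and in $\R^d$ are denoted by $B_r$ and $B'_r$. We abbreviate $u_N:=\partial_{x_N}u$ and $u_e:=\partial_eu$. Positive constants $c$ and $C$ may depend on $L$, $W$ and $u$. For $R\ge1$ and $\xi\in\R^d$ we put
\[
\chi_R(\xi):=\min\Big\{1,\frac{|\xi|}R\Big\},\qquad
\omega(R):=\frac1{R^2}\Big(1+\int_0^Rk(r)\,dr\Big).
\]
Since $k$ is non-negative and non-increasing,
\begin{equation}\label{scal}
R\,\omega(R)\text{ is non-increasing and }R^2\omega(R)\text{ is non-decreasing.}
\end{equation}

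\noindent\textbf{Organization of the paper.} Section \ref{sec:conv} contains the reduction to a convolution equation and the estimates on its kernel. The transition layers are studied in Section \ref{sec:layers}, and the growth lemma is proved in Section \ref{sec:growth}. Theorems \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{sec:thm1} and \ref{sec:thm2}.

\section{Reduction to a convolution equation}\label{sec:conv}

For $\lambda>0$, let $G_\lambda(dz):=\int_0^\infty e^{-\lambda t}\,\mathbb P(X_t\in dz)\,dt$. This is an even measure of mass $1/\lambda$, and the resolvent identity gives
\begin{equation}\label{res}
G_\lambda=\sum_{n\ge1}(\lambda'-\lambda)^{n-1}G_{\lambda'}^{*n}\qquad\text{for }0<\lambda<\lambda'.
\end{equation}
We fix
\[
\Lambda:=1+2\max_{[m_-,m_+]}|W''|,\qquad\beta(t):=t-\frac{W'(t)}\Lambda,\qquad\mu:=\Lambda G_\Lambda.
\]
Thus $\mu$ is an even probability measure, and $1/2\le\beta'\le3/2$ on $[m_-,m_+]$.

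\begin{lemma}\label{lem:reg}
Every bounded solution of \eqref{eq} has a uniformly continuous representative, which satisfies
\begin{equation}\label{conv}
u=\mu*\beta(u)\qquad\text{in }\R^N.
\end{equation}
If $u$ is monotone in $N$ linearly independent directions, then it is globally Lipschitz.
\end{lemma}

\begin{proof}
Any mollification $\tilde u$ of $u$ has bounded derivatives of all orders. Hence $\tilde u=G_\Lambda*(\Lambda\tilde u-L\tilde u)$ by Dynkin's formula. Passing to the limit gives \eqref{conv} almost everywhere.

Let $b^*:=\max_{[m_-,m_+]}\beta'$. By ($L1$), we have $b^*<(\Lambda+a)/\Lambda$, and the singular part of $\mu$ has mass at most $\Lambda/(\Lambda+a)$. So we can write $\mu=g\,dz+\mu'$, where $g\ge0$ is bounded with compact support, $\mu'\ge0$, and $b^*\mu'(\R^N)<1$. Let $\delta_yu:=u(\cdot+y)-u$. Applying $\delta_y$ to \eqref{conv} and absorbing the term with $\mu'$, we obtain
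\[
\|\delta_yu\|_{\infty}\le C\|g*\delta_y\beta(u)\|_\infty\le C\|\delta_yg\|_{L^1}.
\]
This proves the uniform continuity, and then \eqref{conv} holds everywhere.

If $u$ is monotone in the direction of $y$, the integral of $|\delta_y\beta(u)|$ over any line parallel to $y$ is at most $C|y|$. Therefore $\|g*\delta_y\beta(u)\|_\infty\le C|y|$, which gives the last assertion.
\end{proof}

In the next two lemmas we write $X_t=X_t^0+\sum_{i\le n_t}Y_i$. Here $X^0$ is the L\'evy process associated with $\mathsf A$ and $\nu_0$, and the sum is an independent compound Poisson process with jump measure $K\,dz$. Note that $\mathbb E|X^0_t|^2\le Ct$.

\begin{lemma}\label{lem:lower}
For every $\rho>0$ there is $c_\rho>0$ such that
\begin{equation}\label{low1}
\mu\ge c_\rho\mathbf 1_{B_\rho}\,dz.
\end{equation}
In case ($b$) of ($L2$), we also have
\begin{equation}\label{low2}
\mu\ge c\,k(1+|z|)\,(1+|z|)^{-N}dz.
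\end{equation}
\end{lemma}

\begin{proof}
By ($L1$), the measure $G_{\Lambda+1}$ is not singular. So it dominates $g\,dz$ for some nonzero, even, bounded function $g\ge0$. The function $g*g$ is continuous and positive at the origin. Hence $g^{*2n}\ge c$ on $B_\rho$ for some $n$, and \eqref{low1} follows from \eqref{res}.

For $|z|\le r_0+1$, the bound \eqref{low2} follows from \eqref{low1}. Keeping only the event $\{n_t=1\}$, we find
\[
\mathbb P(X_t\in dz)\ge t\,e^{-t\int K}\,\mathbb E\big[K(z-X_t^0)\big]\,dz.
\]
For small $t$ we have $\mathbb P(|X^0_t|\le1)\ge1/2$. If $|z|\ge r_0+1$ and $|y|\le1$, then $K(z-y)\ge\kappa\,k(1+|z|)(1+|z|)^{-N}$. An integration in $t$ gives \eqref{low2}.
\end{proof}

The following estimate shows that jumps which land in a layer are controlled by an $(N-1)$-dimensional quantity.

\begin{lemma}\label{lem:upper}
Let $\lambda>0$, and let $S\subset\R^N$ be a Borel set that meets every vertical line in a set of length at most $\ell$. Then
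\[
\int_{\R^N}\mathbf 1_S(x+z)\,\chi_R(z')^2\,G_\lambda(dz)\le C\,\omega(R)
\]
for all $x\in\R^N$ and $R\ge1$, with $C$ independent of $x$ and $R$.
\end{lemma}

\begin{proof}
We have $K(z)\le k(|z'|)|z'|^{-N}$. Hence, for every $y\in\R^N$,
\begin{equation}\label{onejump}
\begin{split}
\int\mathbf 1_S(y+z)\,\chi_R(z')^2K(z)\,dz
&\le C\ell\Big(\frac1{R^2}\int_0^Rk(r)\,dr+\int_R^\infty\frac{k(r)}{r^2}\,dr\Big)\\
&\le C\ell\,\omega(R),
\end{split}
\end{equation}
where we used $Rk(R)\le\int_0^Rk$. Since $\chi_R$ is subadditive,
\[
\chi_R(X_t')^2\le(n_t+1)\Big(R^{-2}|X^0_t|^2+\sum_{i\le n_t}\chi_R(Y_i')^2\Big).
\]
We multiply by $\mathbf 1_S(x+X_t)$ and take expectations. In the term containing $Y_i$, we condition on all the other variables and apply \eqref{onejump}. This yields
\[
\mathbb E\big[\mathbf 1_S(x+X_t)\chi_R(X_t')^2\big]\le C\,\mathbb E\big[(n_t+1)^2\big]\big(tR^{-2}+\omega(R)\big)\le C(1+t)^3\omega(R).
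\]
It remains to integrate against $e^{-\lambda t}dt$.
\end{proof}

\section{Wells and transition layers}\label{sec:layers}

In this section $u$ is a non-constant bounded solution such that, for some $\Gamma>0$,
\begin{equation}\label{cone}
u(x+z)\ge u(x)\qquad\text{whenever }z_N\ge\Gamma|z'|.
\end{equation}
By Lemma \ref{lem:reg}, $u$ is Lipschitz. By \eqref{cone}, for every $x'$ we have $u(x',x_N)\to m_\pm$ as $x_N\to\pm\infty$. Passing to the limit in \eqref{conv}, we find $\beta(m_\pm)=m_\pm$, that is, $W'(m_\pm)=0$.

We introduce the modified potential
\begin{equation}\label{V}
V(t):=\int_{m_-}^t\big(\tau-\beta(\tau)\big)\beta'(\tau)\,d\tau=\frac{W(t)-W(m_-)}\Lambda-\frac{W'(t)^2}{2\Lambda^2}.
\end{equation}
On $[m_-,m_+]$, the functions $V$ and $W$ have the same critical points, and these include the endpoints. At such points $\Lambda V=W-W(m_-)$. Consequently
\begin{equation}\label{same}
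V\text{ and }W\text{ have the same minimum points on }[m_-,m_+].
\end{equation}

\begin{proposition}\label{prop:layers}
We have $W(m_-)=W(m_+)=\min_{[m_-,m_+]}W$. If $T\subset[m_-,m_+]$ is compact and $W>W(m_-)$ on $T$, then there is $c>0$ such that $u_N\ge c$ a.e.\ in $u^{-1}(T)$.
\end{proposition}

\begin{proof}
Let $v:=\beta(u)$ and $m_*:=m_+-m_-$.

\emph{Step 1) A Hamiltonian identity.} Given $t\in(m_-,m_+]$, we split $v=v_1+v_2$ with $v_1:=\min\{v,\beta(t)\}$. Then $v_2\ge0$, $\partial_Nv_1\ge0$ and $v_2\,\partial_Nv_1=0$. Let $\eta(x')$ be the characteristic function of a ball of radius $r$ in $\R^d$. By \eqref{conv}, we have $u-\beta(u)=\mu*v-v$. We multiply this by $\eta\,\partial_Nv_1$ and integrate, obtaining
\[
|B_r'|\,V(t)=\iint\eta(x')\,\Theta(x',z)\,dx'\,\mu(dz)+\int\eta\;\partial_Nv_1\;\mu*v_2\,dx,
\]
where
\[
\Theta(x',z):=\int_\R\partial_Nv_1(x)\big(v_1(x+z)-v_1(x)\big)\,dx_N.
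\]
We have $|\Theta|\le m_*^2$. Since the limits of $v_1$ as $x_N\to\pm\infty$ do not depend on $x'$,
\[
\Theta(x',z)+\Theta(x'+z',-z)=-\frac12\int_\R\partial_N\big[(v_1(x+z)-v_1(x))^2\big]\,dx_N=0.
\]
As $\mu$ is even, the term containing $\Theta$ is equal to
\[
\frac12\iint\big(\eta(x')-\eta(x'+z')\big)\Theta(x',z)\,dx'\,\mu(dz).
\]
Therefore
\begin{equation}\label{ham}
\Big|V(t)-\frac1{|B'_r|}\int\eta\;\partial_Nv_1\;\mu*v_2\,dx\Big|\le\eps(r):=C\int\min\Big\{1,\frac{|z|}r\Big\}\,\mu(dz).
\end{equation}
Here $\eps(r)$ depends neither on $t$ nor on the center of the ball, and $\eps(r)\to0$ as $r\to\infty$. It follows that $V\ge0=V(m_-)$. Also $V(m_+)=0$, because $v_2\equiv0$ when $t=m_+$. By \eqref{same}, this proves the first assertion.

\emph{Step 2) The lower bound.} By \eqref{same}, there is $\delta>0$ such that $V\ge\delta$ on $T$. Set $\delta_1:=\delta/(8m_*)$, and fix $r$ and $\rho$ with
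\[
\eps(r)\le\delta/2,\qquad m_*\,\mu(\{|z|>\rho\})\le\delta_1.
\]
Let $\bar x$ satisfy $t:=u(\bar x)\in T$, and apply \eqref{ham} in $B_r'(\bar x')$. The function $\partial_Nv_1$ vanishes a.e.\ outside $\{u<t\}$, and its integral on each vertical line is at most $m_*$. So there is a point $x$ with
\[
|x'-\bar x'|<r,\qquad u(x)<t,\qquad\mu*v_2(x)\ge2\delta_1.
\]
Hence $v(x+z)\ge v(\bar x)+\delta_1$ for some $z$ with $|z|\le\rho$.

Since $u(x)<u(\bar x)$, property \eqref{cone} gives $x_N<\bar x_N+\Gamma r$. Using \eqref{cone} again, with $D:=\Gamma r+\rho+\Gamma(r+\rho)$, we get $v(\bar x+De_N)\ge v(\bar x)+\delta_1$. It follows that
\[
v\big(\bar x+(y',D+\Gamma)\big)-v\big(\bar x+(y',-\Gamma)\big)\ge\delta_1\qquad\text{for all }|y'|\le1.
\]
Thus the integral of $\partial_Nv$ over $B_{D+\Gamma+1}(\bar x)$ is at least $\delta_1|B_1'|$. Finally, $u_N=\mu*\partial_Nv$ almost everywhere and $\partial_Nv\ge0$, so the claim follows from \eqref{low1}.
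\end{proof}

\section{A growth lemma for jump kernels on finitely many layers}\label{sec:growth}

Let $I_1,\dots,I_n$ be disjoint compact intervals of positive length, and let $T$ be their union. We set $Y:=\R^d\times T$ and $Q_R:=B_R'\times T$, and we call $\R^d\times I_i$ the $i$-th \emph{layer}. Points of $Y$ are written $p=(\xi,t)$ and $q=(\zeta,\tau)$. We consider a non-negative kernel $J(p,dq)$ on $Y$ with the following properties.

\begin{itemize}
\item[($J1$)] The measure $J(p,dq)\,dp$ is symmetric. For all $p\in Y$ and $R\ge1$,
\[
J(p,Y)\le C,\qquad\int_Y\chi_R(\xi-\zeta)^2J(p,dq)\le C\omega(R).
\]
\item[($J2$)] There are numbers $\alpha_l\ge0$, $l\ge0$, such that $\sum_{2^l\le R}\alpha_l4^l\ge cR^2\omega(R)$ for all $R\ge1$, and
\[
J(p,dq)\ge\sum_{l\ge0}\alpha_l\,2^{-ld}\,\mathbf 1_{\{|\xi-\zeta|\le2^l\}}\,dq\qquad\text{for $p$ and $q$ in the same layer.}
\]
\end{itemize}
In particular $\alpha_0>0$. No lower bound is assumed between different layers. A bounded function $v$ is \emph{harmonic} if $\int_Y(v(q)-v(p))J(p,dq)=0$ for a.e.\ $p$. For $A\subset Y$ we write
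\[
\mathcal E_A(w):=\int_A\int_A(w(p)-w(q))^2J(p,dq)\,dp.
\]

\begin{proposition}\label{prop:growth}
For every $\eps\in(0,1)$ there is $\delta>0$ with the following property. Let $v\ge0$ be bounded and harmonic, let $R\ge4$, and suppose that
\[
|\{v\ge1\}\cap(B_R'\times I_i)|\ge\eps\,|B_R'\times I_i|\qquad\text{for every }i=1,\dots,n.
\]
Then $v\ge\delta$ a.e.\ in $Q_{R/4}$.
\end{proposition}

The proof rests on two lemmas. The first is a Poincar\'e inequality.

\begin{lemma}\label{lem:poinc}
Let $I=I_i$ and $R\ge1$. Let $E\subset\R^d$ be measurable, and let $E_\rho$ denote its $\rho$-neighborhood. For every bounded measurable function $w$,
\begin{equation}\label{poinc}
\frac{\omega(R)}{R^d}\int_{E\times I}\int_{B_R'(\xi)\times I}(w(p)-w(q))^2\,dq\,dp\le C\,\mathcal E_{E_{3R}\times I}(w).
\end{equation}
Moreover, let $c_1:=\frac12|B_1'|\min_i|I_i|$. If $|\{w\ne0\}|\le c_1R^d$, then
\begin{equation}\label{FK}
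\omega(R)\int_Yw^2\le C\,\mathcal E_Y(w).
\end{equation}
\end{lemma}

\begin{proof}
For $y\in\R^d$ and $F\subset\R^d$, let
\[
\Delta_F(y):=\int_F\int_I\int_I\big(w(\xi+y,\tau)-w(\xi,t)\big)^2\,d\tau\,dt\,d\xi.
\]
Fix $|z|\le R$ and $1\le r\le R$, and set $m:=\lceil2R/r\rceil\le3R/r$. Given $y\in B'_{r/2}$, we go from $\xi$ to $\xi+z$ by alternating $m$ times the steps $y$ and $z/m-y$. Both steps lie in $B_r'$, and all the intermediate points are within distance $2R$ of $\xi$. We assign to each intermediate point its own variable in $I$ and average over it. Minkowski's inequality gives
\[
\Delta_E(z)^{1/2}\le m\Big(\Delta_{E_{2R}}(y)^{1/2}+\Delta_{E_{2R}}(z/m-y)^{1/2}\Big).
\]
Squaring and averaging in $y$, we get
\[
\frac{r^2}{R^2}\,\Delta_E(z)\le\frac C{r^d}\int_{B_r'}\Delta_{E_{2R}}(y)\,dy.
\]
We take $r=2^l\le R$, multiply by $\alpha_l$ and sum over $l$. By ($J2$), this gives $\omega(R)\Delta_E(z)\le C\,\mathcal E_{E_{3R}\times I}(w)$. Averaging over $z\in B_R'$ proves \eqref{poinc}.

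If $|\{w\ne0\}|\le c_1R^d$, then $w$ vanishes on at least half of each set $B_R'(\xi)\times I_i$. So \eqref{FK} follows from \eqref{poinc} with $E=\R^d$, after summing over the layers.
\end{proof}

\begin{lemma}\label{lem:DG}
There are $\eps_0>0$ and $c>0$ with the following property. If $v\ge0$ is bounded and harmonic, $R\ge4$ and $|\{v<1\}\cap Q_R|\le\eps_0R^d$, then $v\ge c$ a.e.\ in $Q_{R/4}$.
\end{lemma}

\begin{proof}
For $m\ge0$, we set
\[
\lambda_m:=\tfrac12+2^{-m-1},\qquad R_m:=\lambda_mR,\qquad A_m:=|\{v<\lambda_m\}\cap Q_{R_m}|.
\]
We claim that, if $\eps_0\le c_1$ is small enough, then $A_m<c_1$ for some $m$. Suppose instead that $A_m\ge c_1$ for all $m$.

Let $w:=(\lambda_m-v)_+$, so that $0\le w\le1$. Let $\eta(\xi)$ be a cutoff which equals $1$ in $B'_{R_{m+1}}$, vanishes outside $B'_{R_m}$, and satisfies $|\eta(\xi)-\eta(\zeta)|\le2^{m+2}\chi_R(\xi-\zeta)$. By convexity, $\int(w(q)-w(p))J(p,dq)\ge0$. We test this inequality with $\eta^2w$, and we use the symmetry of $J$ and the identity
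\[
(\eta_1w_1-\eta_2w_2)^2=(w_1-w_2)(\eta_1^2w_1-\eta_2^2w_2)+w_1w_2(\eta_1-\eta_2)^2.
\]
The result is
\[
\mathcal E_Y(\eta w)\le\iint w(p)w(q)\big(\eta(\xi)-\eta(\zeta)\big)^2J(p,dq)\,dp\le C4^m\omega(R)A_m.
\]
For the last step we used ($J1$), noting that the integrand vanishes unless $p$ or $q$ belongs to $\{v<\lambda_m\}\cap Q_{R_m}$.

Now let $r:=(A_m/c_1)^{1/d}\in[1,R]$. We apply \eqref{FK} to $\eta w$ with radius $r$. Since $\eta w\ge2^{-m-2}$ on $\{v<\lambda_{m+1}\}\cap Q_{R_{m+1}}$, we deduce from \eqref{scal} that
\[
A_{m+1}\le C16^m\frac{\omega(R)}{\omega(r)}A_m\le C16^m\frac rR\,A_m.
\]
Thus $y_m:=A_m/R^d$ satisfies $y_{m+1}\le C16^my_m^{1+1/d}$. If $\eps_0$ is small, then $y_m\le16^{-md}y_0$ by induction. This contradicts $A_m\ge c_1$ and proves the claim.

In particular, $|\{v<1/2\}\cap Q_{R/2}|<c_1$. For a.e.\ $p\in B'_{R/4}\times I_i$, harmonicity and ($J2$) now give
\[
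Cv(p)\ge\int_Yv(q)\,J(p,dq)\ge\alpha_0\int_{B_1'(\xi)\times I_i}v\ge\frac{\alpha_0c_1}2.\qedhere
\]
\end{proof}

\begin{proof}[Completion of the proof of Proposition \ref{prop:growth}]
Let $\delta_1\in(0,1/2)$ and $\bar v:=v+\delta_1$. Let $\eta(\xi)$ equal $1$ in $B'_{7R}$, vanish outside $B'_{8R}$, and satisfy $|\eta(\xi)-\eta(\zeta)|\le\chi_R(\xi-\zeta)$. We test the equation for $\bar v$ with $\eta^2/\bar v$, and we use the identity
\[
(v_1-v_2)\Big(\frac{\eta_1^2}{v_1}-\frac{\eta_2^2}{v_2}\Big)=(\eta_1-\eta_2)^2-\Big(\eta_1\sqrt{\frac{v_2}{v_1}}-\eta_2\sqrt{\frac{v_1}{v_2}}\Big)^2.
\]
When $\eta_1=\eta_2=1$, the last square is at least $(\log v_1-\log v_2)^2$. Hence, by ($J1$),
\[
\mathcal E_{Q_{7R}}(\log\bar v)\le\iint\big(\eta(\xi)-\eta(\zeta)\big)^2J(p,dq)\,dp\le C\omega(R)R^d.
\]
We apply \eqref{poinc} with $E=B_R'$ and radius $2R$. Since $\omega(R)\le4\omega(2R)$, we obtain
\[
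\int_{B_R'\times I_i}\int_{B_R'\times I_i}\big(\log\bar v(p)-\log\bar v(q)\big)^2\,dq\,dp\le CR^{2d}\qquad\text{for every }i.
\]
Now $\log\bar v\ge0$ on $\{v\ge1\}$, while $\log\bar v\le\log(2\delta_1)<0$ on $\{v<\delta_1\}$. Our assumption therefore gives
\[
|\{v<\delta_1\}\cap Q_R|\le\frac{CR^d}{\eps\log^2(2\delta_1)}.
\]
If $\delta_1$ is small in terms of $\eps$, then Lemma \ref{lem:DG} applies to $v/\delta_1$, and the proof is complete.
\end{proof}

\section{Symmetry of solutions that are monotone in a cone}\label{sec:thm1}

We now prove Theorem \ref{thm:1}. We may suppose that $u$ is not constant. The directions along which $u$ is non-decreasing form a convex cone with nonempty interior. Since ($L1$) and ($L2$) are invariant under rotations, we may assume \eqref{cone}. We fix a unit vector $e$ orthogonal to $e_N$ and set $\sigma:=u_e/u_N$. Our goal is to show that $u_e$ is a constant multiple of $u_N$.

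\subsection{Coordinates on the layers}
The minimum points of $W$ on $[m_-,m_+]$ are nondegenerate critical points, so there are finitely many of them. They include $m_\pm$, by Proposition \ref{prop:layers}. We remove a small open neighborhood of each of them from $[m_-,m_+]$. What remains is a union $T$ of disjoint compact intervals $I_1,\dots,I_n$ of positive length, and
\begin{equation}\label{theta}
\beta'\le\theta<1\qquad\text{on }[m_-,m_+]\setminus T
\end{equation}
for some constant $\theta$. Let $S:=u^{-1}(T)$. By Proposition \ref{prop:layers}, applied to a slightly larger set than $T$, we have $u_N\ge c$ a.e.\ in an open neighborhood of $S$.

Consequently, for every $(\xi,t)\in Y:=\R^d\times T$ there is a unique number $h(\xi,t)$ with $u(\xi,h(\xi,t))=t$. The function $h$ is $\Gamma$-Lipschitz in $\xi$, by \eqref{cone}. It is increasing in $t$, and Lipschitz in $t$ on each $I_i$. So the map $x\mapsto p=(x',u(x))$ is bi-Lipschitz from $u^{-1}(I_i)$ onto $\R^d\times I_i$. We use it to identify $S$ with $Y$. Then
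\begin{equation}\label{hod}
dp=u_N\,dx,\qquad\partial_eh=-\sigma\quad\text{a.e.\ in }Y.
\end{equation}
We choose Borel representatives such that $c\le u_N\le C$ and $|\sigma|\le\Gamma$ everywhere in $S$. The vertical sections of $S$ have bounded length. Moreover,
\begin{equation}\label{dist}
|x-y|\le C(1+|x'-y'|)\qquad\text{if $x$ and $y$ lie in the same layer.}
\end{equation}

\subsection{Elimination of the region outside the layers}
Let $b:=\beta'(u)$. Differentiating \eqref{conv}, we see that every directional derivative $\psi$ of $u$ satisfies $\psi=\mu*(b\psi)$ almost everywhere. Let $P$ be the convolution with $\mu$, and let $B$ be the multiplication by $b\mathbf 1_{\R^N\setminus S}$. The equation becomes $\psi=PB\psi+P(b\mathbf 1_S\psi)$. By \eqref{theta}, the operator $PB$ has norm at most $\theta$ on $L^\infty$. Hence
\begin{equation}\label{BS}
\psi=\mathcal G(b\mathbf 1_S\psi)\quad\text{a.e.\ in }\R^N,\qquad\text{where }\mathcal G:=\sum_{m\ge0}(PB)^mP.
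\end{equation}
Each term of the series is a symmetric operator. So the kernel $\mathcal G(x,dy)$ is symmetric with respect to the Lebesgue measure. By \eqref{res}, it satisfies
\begin{equation}\label{Gb}
\mu(dy-x)\le\mathcal G(x,dy)\le\sum_{m\ge0}\theta^m\mu^{*(m+1)}(dy-x)=\Lambda\,G_{(1-\theta)\Lambda}(dy-x).
\end{equation}
For $x,y\in S$, we define
\[
J(x,dy):=b(x)\,b(y)\,u_N(y)\,\mathcal G(x,dy),
\]
and we regard $J$ as a kernel on $Y$.

\begin{lemma}\label{lem:J}
The kernel $J$ satisfies ($J1$) and ($J2$), and $\sigma$ is harmonic.
\end{lemma}

\begin{proof}
The measure $J(x,dy)\,u_N(x)\,dx$ is symmetric, and $u_N\,dx=dp$. The bounds in ($J1$) follow from \eqref{Gb} and Lemma \ref{lem:upper}. Using \eqref{BS} with $\psi=u_e$ and with $\psi=u_N$, we get
\[
\int_S\big(\sigma(y)-\sigma(x)\big)J(x,dy)=b(x)\big(u_e(x)-\sigma(x)u_N(x)\big)=0
\]
for a.e.\ $x\in S$.

We turn to ($J2$). By \eqref{Gb}, we have $J(x,dy)\ge\frac14u_N(y)\,\mu(dy-x)$. From \eqref{low1}, \eqref{hod} and \eqref{dist}, it follows that
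\begin{equation}\label{Jloc}
J(p,dq)\ge c\,\mathbf 1_{\{|\xi-\zeta|\le1\}}\,dq\qquad\text{on each layer.}
\end{equation}
In case ($a$) of ($L2$) this is enough, since $R^2\omega(R)$ is bounded.

In case ($b$), formulas \eqref{low2} and \eqref{dist} provide a constant $C_1\ge1$ such that, on each layer,
\[
J(p,dq)\ge c\,k(C_12^l)\,2^{-lN}dq\qquad\text{for }|\xi-\zeta|\le2^l,\quad l\ge0.
\]
These lower bounds decrease geometrically in $l$, so we may sum them after reducing $c$. Together with \eqref{Jloc}, this gives the lower bound in ($J2$) with $\alpha_0=c$ and $\alpha_l=c\,k(C_12^l)2^{-l}$ for $l\ge1$. Since $k$ is bounded and non-increasing,
\[
\sum_{2^l\le R}\alpha_l4^l\ge c\Big(1+\int_0^Rk(r)\,dr\Big)=cR^2\omega(R).\qedhere
\]
\end{proof}

\subsection{The layers cannot cross}
We are ready to conclude.

\begin{proof}[Completion of the proof of Theorem \ref{thm:1}]
Let $\overline\sigma$ and $\underline\sigma$ be the essential supremum and infimum of $\sigma$ on $Y$. We claim that
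\begin{equation}\label{minavg}
\lim_{R\to\infty}\ \min_{1\le i\le n}\ \frac1{|B_R'\times I_i|}\int_{B_R'\times I_i}(\overline\sigma-\sigma)\,dp=0.
\end{equation}
Otherwise there are $\eps\in(0,\Gamma)$ and radii $R_j\to\infty$ for which all these averages are at least $2\eps$. Since $0\le\overline\sigma-\sigma\le2\Gamma$, the set $\{\overline\sigma-\sigma\ge\eps\}$ then fills a fraction at least $\eps/(2\Gamma)$ of each $B'_{R_j}\times I_i$. By Lemma \ref{lem:J} and Proposition \ref{prop:growth}, we get $\overline\sigma-\sigma\ge\delta\eps$ a.e.\ in $Q_{R_j/4}$, with $\delta>0$ independent of $j$. This contradicts the definition of $\overline\sigma$, and \eqref{minavg} is proved. The same statement holds for $\sigma-\underline\sigma$.

So there are radii $R_j\to\infty$ and two fixed indices $i$ and $i'$, possibly equal, with the following property. The average of $\overline\sigma-\sigma$ over $B'_{R_j}\times I_i$ and the average of $\sigma-\underline\sigma$ over $B'_{R_j}\times I_{i'}$ both tend to zero. Consider the mean heights
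\[
H(\xi):=\frac1{|I_i|}\int_{I_i}h(\xi,t)\,dt,\qquad\tilde H(\xi):=\frac1{|I_{i'}|}\int_{I_{i'}}h(\xi,t)\,dt.
\]
Both functions are $\Gamma$-Lipschitz. Up to a subsequence, $H(R_j\xi)/R_j$ and $\tilde H(R_j\xi)/R_j$ converge uniformly in $B_1'$ to functions $H_\infty$ and $\tilde H_\infty$, which vanish at the origin. By \eqref{hod}, we have $\partial_eH_\infty=-\overline\sigma$ and $\partial_e\tilde H_\infty=-\underline\sigma$ in $B_1'$. Therefore
\[
\tilde H_\infty(re)-H_\infty(re)=(\overline\sigma-\underline\sigma)\,r\qquad\text{for all }r\in(-1,1).
\]
On the other hand, $\tilde H-H$ does not change sign, because $h$ is increasing in $t$. Hence $\overline\sigma=\underline\sigma$.

Thus $\psi:=u_e-\overline\sigma u_N$ vanishes a.e.\ in $S$. By \eqref{BS}, it vanishes a.e.\ in $\R^N$. Taking $e=e_1,\dots,e_{N-1}$, we conclude that $\nabla u$ is parallel to a fixed vector, and so $u$ is one-dimensional.
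\end{proof}

\section{Symmetry of solutions with one Lipschitz level set}\label{sec:thm2}

In this section we prove Theorem \ref{thm:2}, of which Corollary \ref{cor} is a special case. Now $m_\pm=\pm1$, and $\beta$ is an increasing bijection of $[-1,1]$. The derivation of \eqref{same} used only the fact that $W'(m_\pm)=0$. So the function $V$ in \eqref{V} is positive in $(-1,1)$ and vanishes at $\pm1$. We let $\Gamma>0$ be a Lipschitz constant for $\varphi$, and we set $\varrho(x):=x_N-\varphi(x')$.

\subsection{Uniform convergence to the wells}
We first construct a strict subsolution which is constant outside a ball.

\begin{lemma}\label{lem:sub}
Let $\delta\in(0,1-t_0)$. There are $\eps>0$, $R>0$ and a Borel function $g:\R^N\to[t_0,1-\eps]$ such that $g=t_0$ outside $B_R$, $\sup g>1-\delta$, and
\[
\mu*\beta(g)=g+\eps\qquad\text{in }\{g>t_0\}.
\]
\end{lemma}

\begin{proof}
Let $\gamma:=\beta^{-1}$, $s_0:=\beta(t_0)$ and $\eps:=\min\{\delta,\frac13\min_{[t_0,1-\delta]}V\}$. We consider functions $w:\R^N\to[s_0,1]$ which equal $s_0$ outside $B_R$. We start from $w_0:=1$ in $B_R$, and we define
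\[
w_{m+1}:=\beta\big(\max\{t_0,\ \mu*w_m-\eps\}\big)\qquad\text{in }B_R.
\]
By induction, the sequence $w_m$ is non-increasing. Let $w$ be its limit and $g:=\gamma(w)$. Then $g=\max\{t_0,\mu*\beta(g)-\eps\}$ in $B_R$. It remains to show that $\sup g>1-\delta$ if $R$ is large.

To this end, we introduce the energy
\begin{align*}
F(w)&:=\frac14\iint\big(w(x+z)-w(x)\big)^2\mu(dz)\,dx+\int_{B_R}\big(V(\gamma(w))+\eps w\big)\\
&\phantom{:}=\int_{B_R}\Phi(w)-\frac12\int_{B_R}(w-s_0)\,\mu*(w-s_0),
\end{align*}
where $\Phi(r):=V(\gamma(r))+\eps r+\frac12(r-s_0)^2$. We have $\Phi'(r)=\gamma(r)+\eps-s_0$. So, for $x\in B_R$, the value $w_{m+1}(x)$ minimizes the convex function
\[
r\mapsto\Phi(r)-r\,\mu*(w_m-s_0)(x)\qquad\text{over }[s_0,1].
\]
Since $w_m-w_{m+1}\ge0$, it follows that
\[
F(w_{m+1})-F(w_m)\le-\frac12\int(w_m-w_{m+1})\,\mu*(w_m-w_{m+1})\le0.
\]
Hence, for large $R$,
\[
F(w)\le F(w_0)\le|B_R|\Big(\eps+C\int\min\Big\{1,\frac{|z|}R\Big\}\,\mu(dz)\Big)<2\eps|B_R|.
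\]
If we had $g\le1-\delta$ everywhere, then $F(w)\ge(3\eps-\eps)|B_R|$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:unif}
We have $u(x)\to\pm1$ uniformly as $\varrho(x)\to\pm\infty$.
\end{lemma}

\begin{proof}
We treat the limit at $+\infty$. The other one follows by considering $-u(-x)$.

The set $\{\varrho>D_0\}$ is connected, does not meet $\{u=t_0\}$, and contains points where $u$ is close to $1$. So $u>t_0$ in this set. Given $\delta$, take $\eps$, $R$ and $g$ from Lemma \ref{lem:sub}, and fix $\rho$ with $2\mu(\{|z|>\rho\})\le\eps/2$. Choose $D$ so that $B_{R+\rho}(y)\subset\{\varrho>D_0\}$ whenever $\varrho(y)>D$. We define
\[
\mathcal O:=\{y:\ \varrho(y)>D\ \text{ and }\ u(y+x)\ge g(x)\text{ for all }x\in B_R\}.
\]
This set is relatively closed in $\{\varrho>D\}$.

It is also nonempty. Indeed, \eqref{conv} and \eqref{low1} give
\[
1-u(y)\ge\frac12\,\mu*(1-u)(y)\ge c\int_{B_{R+1}(y)}(1-u).
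\]
We take $y=(0,y_N)$ with $y_N\to+\infty$. By uniform continuity, $\inf_{B_R(y)}u\to1$, while $g\le1-\eps$.

Finally, $\mathcal O$ is open. If $y\in\mathcal O$, then $u(y+\cdot)\ge g$ in $B_{R+\rho}$. Therefore, at every point $x$ with $g(x)>t_0$,
\[
u(y+x)=\mu*\beta(u)(y+x)\ge\mu*\beta(g)(x)-\frac\eps2=g(x)+\frac\eps2.
\]
By uniform continuity, $u(\tilde y+x)\ge g(x)$ at all such points when $\tilde y$ is close to $y$. At the points of $B_R$ where $g=t_0$, this inequality is automatic.

By connectedness, $\mathcal O=\{\varrho>D\}$. Choosing $x\in B_R$ with $g(x)>1-\delta$, we conclude that $u>1-\delta$ in $\{\varrho>D+(1+\Gamma)R\}$.
\end{proof}

\subsection{Sliding}
We finally show that $u$ is monotone in a cone of directions.

\begin{proof}[Completion of the proof of Theorem \ref{thm:2}]
Fix $\delta\in(0,1/2)$ and $\theta<1$ such that $\beta'\le\theta$ on $[-1,-1+\delta]\cup[1-\delta,1]$. By Lemma \ref{lem:unif}, there is $D>0$ such that $u\ge1-\delta$ in $\{\varrho\ge D\}$ and $u\le-1+\delta$ in $\{\varrho\le-D\}$.

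Let $\tau=(\tau',1)$ with $c_\tau:=1-\Gamma|\tau'|>0$. Then $\varrho(x+t\tau)\ge\varrho(x)+c_\tau t$ for all $t\ge0$. We set
\[
w_t:=u(\cdot+t\tau)-u,\qquad\Sigma_t:=\{-D\le\varrho\le D-c_\tau t\}.
\]
We claim that
\begin{equation}\label{MP}
\text{if $w_t\ge0$ in $\Sigma_t$, then $w_t\ge0$ in $\R^N$.}
\end{equation}
Indeed, let $M:=\sup\max\{-w_t,0\}$, and suppose that $w_t(x)<0$, so that $x\notin\Sigma_t$. Then either $u(x+t\tau)<u(x)\le-1+\delta$, or $1-\delta\le u(x+t\tau)<u(x)$. In both cases
\[
\beta(u(x+t\tau))-\beta(u(x))\ge-\theta M.
\]
This inequality also holds where $w_t\ge0$. By \eqref{conv}, we get $w_t\ge-\theta M$ everywhere. Hence $M=0$, which proves \eqref{MP}.

For $t>2D/c_\tau$ the set $\Sigma_t$ is empty, so $w_t\ge0$. Thus
\[
t_*:=\inf\{t>0:\ w_{t'}\ge0\text{ in }\R^N\text{ for all }t'\ge t\}
\]
is finite, and $w_{t_*}\ge0$. Suppose that $t_*>0$, and fix an integer $m$ with $c_\tau mt_*\ge2D+1+\Gamma$. For $x\in\Sigma_0$ and $y\in B_1(x)$,
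\[
\sum_{i=-m}^{m-1}w_{t_*}(y+it_*\tau)=u(y+mt_*\tau)-u(y-mt_*\tau)\ge1.
\]
We integrate in $y$ and set $\rho:=1+mt_*|\tau|$. By \eqref{conv} and \eqref{low1},
\[
w_{t_*}(x)\ge\frac12\,\mu*w_{t_*}(x)\ge\frac{c_\rho}2\int_{B_\rho(x)}w_{t_*}\ge\frac{c_\rho|B_1|}{4m}\qquad\text{for all }x\in\Sigma_0.
\]
Since $u$ is uniformly continuous, $w_t\ge0$ in $\Sigma_0\supset\Sigma_t$ for all $t$ close to $t_*$. By \eqref{MP}, this contradicts the definition of $t_*$.

Therefore $t_*=0$, and $u$ is non-decreasing in every direction $(\tau',1)$ with $\Gamma|\tau'|<1$. These directions span $\R^N$. The minimum points of $W$ on $[-1,1]$ are $\pm1$, and they are nondegenerate. Hence $u$ is one-dimensional by Theorem \ref{thm:1}.
\end{proof}

\end{document}
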